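\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage{enumitem}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\alg}{\mathrm{ALG}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\,\mathrm{d}t}

\title{Non-Clairvoyant Flow Time Scheduling with Self-Generated Signals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In non-clairvoyant flow time scheduling, jobs arrive over time at a single machine, and the processing time of a job is revealed only when it completes. Two bounds for deterministic algorithms have stood since the 1990s: a lower bound of $\Omega(n^{1/3})$ on the competitive ratio for $n$ jobs, and an upper bound of $O(1/\eps)$ when the machine has speed $1+\eps$. We show that neither is tight and determine both ratios. With speed $1+\eps$, the optimal deterministic ratio is $\Theta(\eps^{-2/3})$. At unit speed, it is $\Theta(n^{2/5})$ when $n$ is known. Our algorithm takes the idea of signal-triggered preferential executions from scheduling with progress bars, but it generates the signals itself from the lengths of its queues. When $n$ is unknown, the lower bound still applies, and we prove an upper bound of $O(n^{2/3}\log n)$.
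\end{abstract}

\section{Introduction}

We study one of the basic problems of online scheduling: $n$ jobs arrive over time at a single machine, preemption is allowed, and the objective is the total \emph{flow time}, the sum over all jobs of the time from release to completion. If processing times are revealed on arrival, then Shortest Remaining Processing Time is optimal~\cite{Sch68}. A \emph{non-clairvoyant} scheduler learns a processing time only when the job completes. Motwani, Phillips, and Torng~\cite{MPT94} proved that such a scheduler has competitive ratio $\Omega(n^{1/3})$ if it is deterministic, and $\Omega(\log n)$ if it is randomized. The randomized bound is matched by a randomized version of Multilevel Feedback (MLF)~\cite{KP03,BL04}. The deterministic bound is still the one quoted in current work~\cite{GKLSY26}. Every algorithm that avoids idling is $n$-competitive, and we know of no published deterministic guarantee of the form $O(n^{1-\delta})$.

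The standard way around these lower bounds is \emph{speed augmentation}. Kalyanasundaram and Pruhs~\cite{KP00} showed that Shortest Elapsed Time First (SETF) with speed $1+\eps$ is $(1+1/\eps)$-competitive against an optimum with unit speed. Better bounds are known for speeds of at least $2$~\cite{BC98}, but for small $\eps$ the order $1/\eps$ is tight for SETF~\cite{Rou20}. To our knowledge, no deterministic algorithm was known to do better. Under speed augmentation, the construction of~\cite{MPT94} gives a lower bound of only $\Omega(\eps^{-1/2})$.

A more recent line of work gives the scheduler some feedback while it runs a job~\cite{GKLSY25,BCLS25,GKLSY26}. Closest to our approach are the \emph{progress bars} of Benomar, Cosson, Lindermayr, and Schl\"oter~\cite{BCLS25}, who study total completion time without release dates. Their algorithm explores with SETF. When a job emits a signal, it receives a \emph{preferential execution} whose length is proportional to its elapsed time, and if it does not finish, exploration resumes. The bounded length makes a false signal affordable. They also observe that the scheduler may simulate signals, in their case from predicted processing times.

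This raises the following question: \emph{Can a scheduler that receives no feedback at all benefit from signals that it generates itself?} We show that it can, and that this leads to optimal deterministic algorithms for flow time. Our signals report congestion instead of progress. A job that survives its preferential execution had substantial work left for as long as it waited, and we can charge that waiting time to the optimum.

\subsection{Our results}

All algorithms in this paper are deterministic and non-clairvoyant.

\subsubsection{Scheduling with speed augmentation}

\paragraph{Improved lower bound.}
We show in Corollary~\ref{cor:lower} that every algorithm with speed $1+\eps$ has competitive ratio $\Omega(\eps^{-2/3})$. As in~\cite{MPT94}, the adversary leaves the algorithm with many almost finished jobs and then releases a long stream of short jobs. We reach this state at a lower cost for the optimum, by releasing the jobs in adaptively timed batches.

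\paragraph{Optimal algorithm.}
In Theorem~\ref{thm:speed}, we give a matching $O(\eps^{-2/3})$-competitive algorithm for every $\eps\in(0,1]$. It is MLF with a waiting room after each queue, and a room emits a signal when it overflows. The algorithm needs to know $\eps$, but nothing about the instance. The $O(1/\eps)$ guarantee is therefore not the best possible for speed augmentation, although the order $1/\eps$ is optimal in the related $\eps$-clairvoyant model~\cite{GKLSY25}.

\subsubsection{Scheduling at unit speed}

\paragraph{Known number of jobs.}
The same adversary raises the $\Omega(n^{1/3})$ bound of~\cite{MPT94} to $\Omega(n^{2/5})$, even if $n$ is known. In Theorem~\ref{thm:known}, we match this bound by simulating the faster machine with a delay. The optimal deterministic ratio on instances with $n$ jobs is thus $\Theta(n^{2/5})$.

\paragraph{Unknown number of jobs.}
Knowledge of $n$ is a common assumption for flow time guarantees that are polynomial in $n$, and in non-preemptive scheduling it provably matters~\cite{GSYZ25}. Without it, a different parameter choice makes our algorithm $O(n^{2/3}\log n)$-competitive (Theorem~\ref{thm:unknown}). In this variant, our upper and lower bounds do not match.

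\subsection{Notation and organization}

Job $j$ has release time $r_j\ge0$ and processing time $p_j>0$. A machine with speed $1+\eps$ performs $1+\eps$ units of \emph{work} per unit of time. In the algorithm's schedule, $e_j(t)$ is the work that $j$ has received by time $t$, and $x_j(t)=p_j-e_j(t)$ is its remaining work. The job is \emph{alive} from $r_j$ until its completion time $C_j$. Let $A(t)$ be the set of alive jobs. Let $O(t)$ be the corresponding set in a fixed optimal schedule, which always has unit speed. Then
\[
\alg=\sum_j (C_j-r_j)=\int_0^\infty |A(t)|\dt,
\qquad
\opt=\int_0^\infty |O(t)|\dt\ \ge\ P:=\sum_j p_j\;.
\]
An algorithm is $c$-competitive if $\alg\le c\cdot\opt$ on every instance. We have not optimized any constants.

Section~\ref{sec:lower} contains the lower bounds, Section~\ref{sec:speed} the algorithm, and Section~\ref{sec:unit} the results for unit speed. The proofs are given in the appendix and do not rely on earlier results.

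\section{Lower bounds for deterministic algorithms}\label{sec:lower}

We first recall the construction of~\cite{MPT94}. The adversary releases $N$ jobs and waits until one of them has received $N$ units of work. It then declares that every job has one unit left. The optimum could have postponed that one job and finished all the others, so a stream of unit jobs now keeps $N$ jobs alive in the algorithm's schedule and two in the optimum's. The first stage costs the optimum up to $N^3$. The stream must be equally long, which gives the exponent $1/3$.

We instead release the $N=k^2$ jobs in $k$ batches of $k$ jobs. The next batch arrives as soon as the algorithm has spent $2N$ units of work either on one job of the current batch or outside that batch. In both cases, the optimum can use this work to get ahead, and it still ends with at most one unfinished job. The future work on the jobs released so far is now always $O(k^3)$: the current batch can absorb $O(N)$ units per job, and the older batches can absorb $O(N)$ units per round. The first stage therefore costs the optimum only $O(N^{5/2})$. Rounds of batches are also used in the lower bound of~\cite{GKLSY25}, where the optimum keeps one additional job after each round.

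\begin{restatable}{theorem}{thmLower}\label{thm:lower}
Let $k\ge2$ and $L\ge k^5$ be integers, and let $0\le\eps\le k^2/(2L)$. For every algorithm with speed $1+\eps$, even one that knows $k$, $L$, and $\eps$, there is an instance with $k^2+L$ jobs on which $\alg\ge \frac{k^2}{20}\,\opt$.
\end{restatable}

For $0<\eps\le 1/16$, take $k=\lfloor(2\eps)^{-1/3}\rfloor$ and $L=k^5$. For $\eps=0$ and $n\ge64$, take $k=\lfloor (n/2)^{1/5}\rfloor$ and $L=n-k^2$. These choices give the following bounds.

\begin{corollary}\label{cor:lower}
Every algorithm with speed $1+\eps$ has competitive ratio $\Omega(\eps^{-2/3})$ as $\eps\to0$. Every algorithm with unit speed has competitive ratio $\Omega(n^{2/5})$ on instances with $n$ jobs, even if it knows $n$.
\end{corollary}

\section{Scheduling with self-generated signals}\label{sec:speed}

Throughout this section, the machine has speed $1+\eps$ with $\eps\in[0,1]$.

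\subsection{The algorithm}

MLF runs each job for geometrically increasing amounts of work and gives priority to the jobs that have received the least. Its weakness is that an adversary can make job after job stop just short of completion. Giving each job a preferential execution right away does not help, because the adversary simply makes the jobs longer. We therefore let a job wait before its preferential execution, so that making it longer has a cost for the optimum.

\paragraph{Levels.}
There is a \emph{level} for every $i\in\mathbb Z$. It has a quantum $z_i=2^i$ and two first-in-first-out lists, a \emph{queue} $Q_i$ and a \emph{waiting room} $W_i$. A job is \emph{at level $i$} if it is in $Q_i\cup W_i$. Jobs advance in three ways.
\begin{itemize}
\item In a \emph{regular execution} at level $i$, the first job of $Q_i$ receives $z_i$ units of work and then moves to the end of $W_i$.
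\item In a \emph{preferential execution} at level $i$, the first job of $W_i$ receives $z_i$ units of work and then moves to the end of $Q_{i+1}$.
\item In a \emph{transfer} at level $i$, all jobs of $W_i$ move, in order and without receiving work, to the end of $Q_{i+1}$.
\end{itemize}
An execution can be interrupted and resumed, and the job stays in its list until the execution ends. A job that completes leaves at once. New jobs start below all levels. As with SETF, this requires infinitesimal preemptions just after a release time, which we make precise in Appendix~\ref{app:basic}. A job enters $W_i$ after between $2z_i$ and $3z_i$ units of work, so a preferential execution is proportional to the work received so far, as in~\cite{BCLS25}.

\paragraph{Phases.}
An \emph{$i$-phase} is a maximal time interval during which some job is at level $i$ or lower. Every $i$-phase lies within an $(i+1)$-phase. Moves and transfers at time $t$ take place before the releases at time $t$. In particular, a release at the moment a phase ends starts a new phase.

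We call $G_i=W_i\cup Q_{i+1}$ the \emph{$i$-th group}. The algorithm maintains two quantities for each $i$:
\begin{itemize}
\item $m_i$, the largest size that $G_i$ has had so far in the current $(i+1)$-phase;
\item $u_i$, the work done at level $i+1$ so far in the current $i$-phase.
\end{itemize}

\paragraph{Signals.}
The algorithm has one parameter, a function $b\colon\{0,1,2,\dots\}\to[16,\infty)$ such that $b(m)$ and $m/b(m)^2$ are both non-decreasing. Then $m/b(m)$ is non-decreasing too. We will use a constant function and the function $\max\{16,\sqrt m\}$. The waiting room $W_i$ has
\[
\emph{capacity}\quad \frac{m_i}{b(m_i)}
\qquad\text{and}\qquad
\emph{budget}\quad \frac{m_i\,z_i}{b(m_i)^2}\;.
\]
We say that $W_i$ \emph{signals} while it holds more jobs than its capacity. Level $i$ is \emph{ready} if $W_i$ signals or $Q_i\neq\emptyset$. To \emph{serve} a ready level $i$ means to work on the preferential execution if $W_i$ signals, and on the regular execution otherwise. Algorithm~\ref{alg:main} gives the rule that is applied at every instant.

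\begin{algorithm}[h]
\caption{MLF with self-generated signals}\label{alg:main}
\While{some job is alive}{
Let $i$ be the lowest level that holds a job.\\
\uIf{level $i$ is ready}{Serve level $i$.}
\uElseIf{level $i+1$ is ready and $u_i$ is less than the budget of $W_i$}{Serve level $i+1$.}
\Else{Transfer $W_i$ to $Q_{i+1}$.}
}
\end{algorithm}

The capacity makes a job wait before its preferential execution. The budget limits how much work on higher levels can overtake the waiting jobs, since the optimum could use that work to finish them. Queue sizes also steer the Balanced MLF algorithm of~\cite{GKLSY26}, which relies on external estimates of the processing times.

\subsection{Performance guarantee}

The analysis uses a fractional count of the jobs at each level,
\[
\Phi_i(t)=\sum_{j\text{ at level }i}\min\left\{1,\frac{x_j(t)}{z_i}\right\}\;.
\]
If an $i$-phase is in progress at time $t$, let $\ell_i(t)$ be the time since it began. Our first lemma is a volume comparison of the kind that is standard for SETF and MLF~\cite{KP00,BL04,GKLSY26}.

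\begin{restatable}{lemma}{lemVolume}\label{lem:volume}
Let $t$ be a time that is not a release time. Summing over all $i$ for which an $i$-phase is in progress at $t$, we have
\[
\sum_i\left(\Phi_i(t)+\frac{\eps\,\ell_i(t)}{z_i}\right)\le 17\,|O(t)|+\sum_i\frac{u_i(t)}{z_i}\;.
\]
\end{restatable}

Up to the last sum, the optimum thus pays for the jobs that are far from completion and for long phases. It remains to control the almost finished jobs. Let $\mathcal E$ be the set of all pairs $(i,E)$ in which $E$ is an $(i+1)$-phase. For such a pair, let $|E|$ be the length of $E$, and let $M=M(i,E)$ be the largest size of $G_i$ during $E$. Every alive job belongs to exactly one group, so
\begin{equation}\label{eq:X}
\alg\le X:=\sum_{(i,E)\in\mathcal E}M\,|E|\;.
\end{equation}
The next lemma is the central step. It shows that a large group is expensive to build, even if all of its jobs are almost finished in the end.

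\begin{restatable}{lemma}{lemGroup}\label{lem:group}
Let $(i,E)\in\mathcal E$, and let $w(i,E)$ be the work done at level $i$ during $E$. Then
\[
\frac{M^2z_i}{512\,b(M)}\le w(i,E)+\int_E\bigl(\Phi_i(t)+\Phi_{i+1}(t)\bigr)\dt\;.
\]
\end{restatable}

The proof distinguishes two ways in which the group can grow.
\begin{itemize}
\item \textbf{By preferential executions:} Many jobs survive a preferential execution. Each of them counted fully towards $\Phi_i$ while it waited for the room to fill.
\item \textbf{By transfers:} Each transfer moves few jobs and is preceded by a full budget of work at level $i+1$. This work goes to older jobs, which therefore had much work left while the first half of the group arrived.
\end{itemize}
The two lemmas combine into one inequality, from which all our upper bounds follow.

\begin{restatable}{proposition}{propMaster}\label{prop:master}
Algorithm~\ref{alg:main} satisfies
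\[
\sum_{(i,E)\in\mathcal E}\left(\frac{M^2z_i}{512\,b(M)}+\frac{\eps\,|E|^2}{2z_i}\right)
\le 35\,\opt+2\sum_{(i,E)\in\mathcal E}\frac{M\,|E|}{b(M)^2}\;.
\]
\end{restatable}

For constant $b$, the left-hand side is $\Omega(\sqrt{\eps/b}\cdot X)$ by the AM--GM inequality, and the last term equals $2X/b^2$. The last term can be absorbed once $b$ is of order $\eps^{-1/3}$. This gives our main result, which is optimal up to a constant factor by Corollary~\ref{cor:lower}.

\begin{restatable}{theorem}{thmSpeed}\label{thm:speed}
Let $\eps\in(0,1]$. With speed $1+\eps$ and the constant parameter $b=16\,\eps^{-1/3}$, Algorithm~\ref{alg:main} is $4480\,\eps^{-2/3}$-competitive.
\end{restatable}

\section{Application to scheduling at unit speed}\label{sec:unit}

\subsection{Known number of jobs}

A unit-speed machine can replay the schedule of a faster one if it lets its clock fall behind. A similar stretching of time turns speed-augmented flow time guarantees into completion time guarantees~\cite{BP04}. Here we need an additive bound on the delay.

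\begin{restatable}{lemma}{lemReplay}\label{lem:replay}
For every $c$-competitive algorithm with speed $1+\eps$, there is an algorithm with unit speed that is $(c+\eps n)$-competitive on instances with at most $n$ jobs.
\end{restatable}

Applied to SETF, the lemma gives a ratio of $O(\sqrt n)$. Applied to Theorem~\ref{thm:speed} with $\eps=n^{-3/5}$, it gives the following bound, which matches Corollary~\ref{cor:lower}.

\begin{theorem}\label{thm:known}
For every $n$, there is an algorithm with unit speed that is $4481\,n^{2/5}$-competitive on instances with at most $n$ jobs.
\end{theorem}

\subsection{Unknown number of jobs}

If $n$ is unknown, a delay that is harmless now may later affect many more jobs. We therefore run Algorithm~\ref{alg:main} directly at unit speed and let $b$ grow with the size of the group. The length of a phase is then bounded through the number of jobs instead of the extra speed.

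\begin{restatable}{theorem}{thmUnknown}\label{thm:unknown}
With unit speed and $b(m)=\max\{16,\sqrt m\}$, Algorithm~\ref{alg:main} is $O(n^{2/3}\log n)$-competitive on instances with $n\ge2$ jobs.
\end{restatable}

\section{Conclusion and open directions}

We determined the deterministic competitive ratio of non-clairvoyant flow time scheduling on one machine, up to constant factors, as a function of the speed and as a function of a known number of jobs. The algorithm shows that preferential executions are useful even when the signals carry no information about the processing times.

Two questions remain. First, when $n$ is unknown, we only know that the optimal ratio lies between $\Omega(n^{2/5})$ and $O(n^{2/3}\log n)$. Second, SETF achieves its guarantee without knowing $\eps$, whereas our parameter $b$ depends on it. We do not know whether a single rule can be $O(\eps^{-2/3})$-competitive for all $\eps$ at once.

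\newpage
\appendix

\section{Proofs of Section~\ref{sec:lower}}

\subsection{Proof of Theorem~\ref{thm:lower}}

\thmLower*

\begin{proof}
Let $N=k^2$ and $D=2N$. The machine offers $1+\eps$ units of work per unit of time, whether or not the algorithm uses them.

\paragraph{The instance.}
There are $k$ rounds, during which no job completes. Round $h$ begins at time $t_h$, where $t_1=0$, with the release of a batch $B_h$ of $k$ jobs. It ends at the first time $t_{h+1}$ at which one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $D$ units of the work offered since $t_h$ have gone to earlier batches or have been left unused;
\item some job of $B_h$ has received $D$ units of work.
\end{enumerate}
At most $(k+1)D$ units of work are offered in a round. Hence the last round ends at a time $T=t_{k+1}\le k(k+1)D\le 4k^4$. Since $\eps\le 1/(2k^3)$, we have
\begin{equation}\label{eq:epsT}
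\eps T\le 2k\le N\;.
\end{equation}
We set $p_j=e_j(T)+1$ for each of the $N$ batch jobs. With these processing times, no job completes by time $T$, so the deterministic algorithm behaves exactly as in the rounds. Finally, we release one job with processing time $1$ at each of the times $T,T+1,\dots,T+L-1$.

\paragraph{The algorithm's cost.}
For $0\le y<L$, the total remaining work at time $T+y$ is at least
\[
N+\lfloor y\rfloor+1-(1+\eps)y\ \ge\ N-\eps L\ \ge\ N/2\;.
\]
Every alive job has at most one unit left, so at least $N/2$ jobs are alive. Thus $\alg\ge NL/2$.

\paragraph{The optimal cost.}
If (b) holds at the end of some round, let $H$ be a job that satisfies (b) in the last such round. Otherwise there is no job $H$, and all references to it below can be ignored. For $g\le h$, let $S_{g,h}$ be the total processing time of the jobs in $B_g\cup\dots\cup B_h$ other than $H$.

We process the batch jobs other than $H$ at unit speed in order of release, without unnecessary idling. The first $h$ batches are then finished by time $\max_{g\le h}(t_g+S_{g,h})$.

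We first show that all of these jobs are finished by time $T$. Fix $g$. If round $g$ ends with (a), then $D$ units of the work offered in $[t_g,T]$ do not go to $B_g\cup\dots\cup B_k$. If it ends with (b), then $H$ belongs to one of these batches and receives at least $D$ units in $[t_g,T]$. In both cases, \eqref{eq:epsT} gives
\[
S_{g,k}\le(1+\eps)(T-t_g)-D+N\le T-t_g\;.
\]

Next, we bound the flow times. Fix $g\le h$. In the algorithm's schedule, the batches $B_g,\dots,B_h$ receive at most $(1+\eps)(t_h-t_g)$ units of work before $t_h$. They receive at most $(k+1)D$ units in round $h$, and by (a) at most $D$ units in each later round. Therefore
\[
S_{g,h}\le (t_h-t_g)+\eps T+2kD+N\le (t_h-t_g)+5k^3\;.
\]
So every batch job other than $H$ has flow time at most $5k^3$.

We then process each of the $L$ unit jobs on arrival, and we process $H$ last. Job $H$ receives at most $D$ units in each round, so $p_H\le kD+1$. Its flow time is at most $T+L+p_H\le L+4k^4+2k^3+1\le L+3k^5$. In total,
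\[
\opt\le 5k^5+L+(L+3k^5)\le 10L\;,
\]
and $\alg/\opt\ge N/20$.
\end{proof}

\section{Proofs of Section~\ref{sec:speed}}

\subsection{Basic properties of Algorithm~\ref{alg:main}}\label{app:basic}

\paragraph{The schedule after a release time.}
Let $S$ be the set of jobs released at time $r$, ordered by index. Consider levels so low that, while $S$ passes through them, no job of $S$ completes, no further job is released, and all older jobs are at least three levels higher.

At such a level $i$, the jobs of $S$ receive their regular executions in index order. Level $i+1$ is served, or $W_i$ is transferred, only after all work on $S$ at level $i$ is over. When the $h$-th job enters $W_i$ we have $m_i=h$, so the pattern of signals does not depend on $i$. The work at level $i$ is therefore one contiguous block, and the blocks of different levels are copies of each other, scaled by $z_i$.

The lengths of these blocks are summable as $i\to-\infty$. We define the schedule just after $r$ to be their concatenation, which uses no information about the processing times. After any such block, Algorithm~\ref{alg:main} makes only finitely many steps before the next release time.

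\begin{lemma}\label{lem:basic}
The following hold for every level $i$.
\begin{enumerate}[label=(\roman*)]
\item The size of $W_i$ never exceeds its capacity by more than $1$, and it is at most the capacity at a transfer.
\item Jobs leave $W_i$ in the order in which they entered. Any two entries into $W_i$ are at least $z_i/2$ time units apart.
\item A job receives at most $2z_i$ units of work at level $i$, and hence at most $4z_i$ units at levels up to $i$.
\item During an $i$-phase, the machine is busy and works only at levels up to $i+1$. All work at levels up to $i$ goes to jobs released in this phase. The value $u_i$ never exceeds the budget of $W_i$.
\item The $(i+1)$-phases have total length at most $\min\{P,16nz_i\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Within an $(i+1)$-phase, $m_i$ does not decrease, and neither do the capacity and the budget of $W_i$. So $W_i$ can only begin to signal when a job enters it. While it signals, there is no regular execution and no transfer at level $i$. The signal ends with the preferential execution of its first job. This proves (i).

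For (ii), both ways of leaving $W_i$ respect the order. The regular executions at level $i$ take place one after another, and each one that ends with an entry into $W_i$ takes at least $z_i/(1+\eps)\ge z_i/2$ time units. For (iii), a job has at most one execution of each kind per level.

For (iv), the algorithm always serves the lowest occupied level or the level above it. A job at level at most $i$ has been at such levels since its release, so it was released in the current $i$-phase. During an $i$-phase, level $i+1$ is served only if $i$ is the lowest occupied level and $u_i$ is less than the budget.

For (v), by (iv) the machine works at levels up to $i+2$ throughout every $(i+1)$-phase, with speed at least $1$. By (iii), the total work at these levels is at most $4nz_{i+2}=16nz_i$. It is also at most $P$.
\end{proof}

If $M(i,E)\ge1$, then some job has received $z_i$ units of work without completing, so $z_i<P$. At most $\log_2(16n)+1$ levels satisfy $P/(16n)\le z_i<P$. Using Lemma~\ref{lem:basic}(v) and a geometric sum for the lower levels, we obtain
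\begin{equation}\label{eq:Y}
Y:=\sum_{(i,E)\in\mathcal E:\ M\ge1}|E|\ \le\sum_{i:\ z_i<P}\min\{P,16nz_i\}\ \le\ (\log_2 n+7)\,P\;.
\end{equation}
In particular, $X\le nY$ is finite.

\subsection{Proof of Lemma~\ref{lem:volume}}

\lemVolume*

\begin{proof}
We omit the argument $t$. Fix $i$ such that an $i$-phase is in progress, and let $J$ be the set of jobs released in this phase up to time $t$. By Lemma~\ref{lem:basic}(iv),
\[
\sum_{j\in J}e_j\ge(1+\eps)\ell_i-u_i\;.
\]
The optimum has completed the jobs of $J\setminus O$ within $\ell_i$ time units, so $\sum_{j\in J\setminus O}p_j\le\ell_i$. It follows that
\[
\sum_{j\in J\setminus O}x_j
=\sum_{j\in J\setminus O}p_j-\sum_{j\in J}e_j+\sum_{j\in J\cap O}e_j
\le u_i-\eps\ell_i+\sum_{j\in J\cap O}e_j\;.
\]
Every job at level $i$ belongs to $J$. The jobs of $J$ have received work only at levels up to $i+1$, so they satisfy $e_j\le 8z_i$ by Lemma~\ref{lem:basic}(iii). Dividing by $z_i$ gives
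\[
\sum_{j\notin O\text{ at level }i}\frac{x_j}{z_i}+\frac{\eps\ell_i}{z_i}
\le\frac{u_i}{z_i}+\sum_{j\in O:\ e_j\le 8z_i}\frac{e_j}{z_i}\;.
\]
We sum this inequality over $i$. A fixed job $j\in O$ contributes at most $\sum_{i:\,z_i\ge e_j/8}e_j/z_i\le16$ to the right-hand side. The jobs of $O$, which are missing on the left-hand side, contribute at most $|O|$ to $\sum_i\Phi_i$. This proves the lemma.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:group}}

\lemGroup*

\begin{proof}
Write $z=z_i$, $b=b(M)$, and $\Gamma=\int_E(\Phi_i+\Phi_{i+1})\dt$. Let $t^*\in E$ be a time at which $|G_i|=M$. Each of these $M$ jobs received a full regular execution at level $i$ during $E$, so $w(i,E)\ge Mz$. If $M\le16b$, then $M^2z/b\le16\,w(i,E)$, and we are done.

From now on, assume $M>16b\ge256$. Number the jobs in $G_i$ at time $t^*$ by $1,\dots,M$ in the order in which they entered $W_i$, and let $a_1<\dots<a_M$ be their entry times. Job $k$ stays in $G_i$ throughout $[a_k,t^*]$. Let $h=\lceil M/2\rceil$.

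During $[a_h,t^*]$ we have $M/2\le m_i\le M$. By the monotonicity assumptions on the parameter, the following holds throughout this interval:
\begin{equation}\label{eq:capacity}
\frac{M}{2b}\le\text{capacity of }W_i\le\frac Mb\;,
\qquad
\text{budget of }W_i\ge\frac{Mz}{2b^2}\;.
\end{equation}
By Lemma~\ref{lem:basic}(i), the room $W_i$ holds at most $M/16+1$ jobs during this interval. Among the jobs $h+1,\dots,M$, at least
\[
\frac{M-1}{2}-\frac M{16}-1\ge\frac{3M}{8}
\]
have therefore moved to $Q_{i+1}$ by time $t^*$. So one of the following two cases applies.

\begin{description}
\item[Case 1: At least $M/8$ of them moved after a preferential execution.]
Let $k$ be such a job, and let $\tau\ge a_k$ be the time at which the signal for its preferential execution began. At time $\tau$, job $k$ is first in $W_i$, and $|W_i|>M/(2b)$ by~\eqref{eq:capacity}. Hence more than $M/(2b)-1\ge M/(4b)$ jobs entered $W_i$ during $(a_k,\tau]$. Lemma~\ref{lem:basic}(ii) gives $\tau-a_k\ge Mz/(8b)$.

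Job $k$ does not complete in its preferential execution, so $x_k(t)>z$ for all $t\le\tau$. It thus contributes $1$ to $\Phi_i$ throughout $[a_k,\tau]$. Summing over these jobs,
\[
\Gamma\ge\frac M8\cdot\frac{Mz}{8b}=\frac{M^2z}{64\,b}\;.
\]

\item[Case 2: At least $M/4$ of them moved in a transfer.]
By Lemma~\ref{lem:basic}(i) and~\eqref{eq:capacity}, a transfer moves at most $M/b$ jobs. So there are at least $b/4$ transfers at level $i$ during $[a_h,t^*]$.

Job $1$ is in $Q_{i+1}$ throughout $[a_h,t^*]$. Otherwise, by Lemma~\ref{lem:basic}(ii), all of the jobs $1,\dots,h$ would be in $W_i$ at time $a_h$, but $h>M/16+1$. Level $i+1$ is therefore ready throughout this interval, and each of these transfers happens because $u_i$ has reached the budget.

Each transfer ends an $i$-phase, and all of these phases except possibly the first lie within $[a_h,t^*]$. Let $y_j$ be the work that job $j$ receives at level $i+1$ during $[a_h,t^*]$. By~\eqref{eq:capacity} and $b\ge16$,
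\[
\sum_j y_j\ge\left(\frac b4-1\right)\frac{Mz}{2b^2}\ge\frac{Mz}{16\,b}\;.
\]

Job $1$ remains in $Q_{i+1}$ until time $t^*$, so no job that entered $W_i$ after it receives work at level $i+1$ before $t^*$. Hence every job $j$ with $y_j>0$ entered $W_i$ no later than $a_1$. Throughout $[a_1,a_h]$, such a job is at level $i$ or $i+1$ and has $x_j(t)\ge y_j$. Since $y_j\le 2z_{i+1}=4z$, it contributes at least $\min\{1,y_j/(2z)\}\ge y_j/(4z)$ to $\Phi_i+\Phi_{i+1}$.

Finally, $a_h-a_1\ge(h-1)z/2\ge Mz/8$ by Lemma~\ref{lem:basic}(ii). We obtain
\[
\Gamma\ge\frac{Mz}{8}\cdot\frac1{4z}\cdot\frac{Mz}{16\,b}=\frac{M^2z}{512\,b}\;.
\]
\end{description}
In both cases, the claimed bound holds.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:master}}

\propMaster*

\begin{proof}
Let $F=\int_0^\infty\sum_i\Phi_i(t)\dt$ and $\Lambda=\sum_{(i,E)\in\mathcal E}M|E|/b(M)^2$. We integrate Lemma~\ref{lem:volume} over time.

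On the left-hand side, an $(i+1)$-phase $E$ contributes
\[
\int_E\frac{\eps\,\ell_{i+1}(t)}{z_{i+1}}\dt=\frac{\eps|E|^2}{4z_i}\;.
\]
On the right-hand side, every $i$-phase lies within an $(i+1)$-phase $E$. During that $i$-phase, $u_i/z_i\le M/b(M)^2$, by Lemma~\ref{lem:basic}(iv) and the monotonicity of $m/b(m)^2$. Therefore
\begin{equation}\label{eq:integrated}
F+\sum_{(i,E)\in\mathcal E}\frac{\eps|E|^2}{4z_i}\le17\,\opt+\Lambda\;.
\end{equation}

Next, we sum Lemma~\ref{lem:group} over $\mathcal E$. For fixed $i$, the $(i+1)$-phases are disjoint. So each unit of work is counted at most once, each $\Phi_i(t)$ is counted at most twice, and
\[
\sum_{(i,E)\in\mathcal E}\frac{M^2z_i}{512\,b(M)}\le P+2F\;.
\]
Adding twice~\eqref{eq:integrated} and using $P\le\opt$ proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:speed}}

\thmSpeed*

\begin{proof}
The constant $b=16\,\eps^{-1/3}\ge16$ is an admissible parameter, and $\eps=4096/b^3$. By the AM--GM inequality, every $(i,E)\in\mathcal E$ satisfies
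\[
\frac{M^2z_i}{512\,b}+\frac{\eps|E|^2}{2z_i}\ge 2M|E|\sqrt{\frac{\eps}{1024\,b}}=\frac{4M|E|}{b^2}\;.
\]
Proposition~\ref{prop:master} now gives $4X/b^2\le35\,\opt+2X/b^2$. Since $X$ is finite by~\eqref{eq:Y}, we conclude with~\eqref{eq:X} that
\[
\alg\le X\le\frac{35}{2}\,b^2\,\opt=4480\,\eps^{-2/3}\,\opt\;.\qedhere
\]
\end{proof}

\section{Proofs of Section~\ref{sec:unit}}

\subsection{Proof of Lemma~\ref{lem:replay}}

\lemReplay*

\begin{proof}
Let $\mathcal A$ be the given algorithm. We simulate it with a virtual clock $\tau(t)$, starting from $\tau(0)=0$. If $\mathcal A$ is idle at virtual time $\tau(t)$, then we idle, and the clock advances at rate $1$. Otherwise the clock advances at rate $1/(1+\eps)$, and we divide our machine among the jobs in the same proportions as $\mathcal A$. (We may assume that $\mathcal A$ uses either all or none of its speed at any time, which holds for Algorithm~\ref{alg:main}. If it uses a fraction $f$, let the clock advance at rate $1/(1+\eps f)$.)

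At time $t$, every job has received exactly the work that it has received under $\mathcal A$ at time $\tau(t)$. Since $\tau(t)\le t$, we know all releases and completions that $\mathcal A$ has seen, and we process only released jobs. The simulation is thus online and non-clairvoyant.

The delay $t-\tau(t)$ grows by at most $\eps$ per unit of work, so it never exceeds $\eps P$. Each job therefore completes at most $\eps P$ later than under $\mathcal A$. The total flow time is at most $c\,\opt+\eps nP\le(c+\eps n)\,\opt$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unknown}}

\thmUnknown*

\begin{proof}
The parameter is admissible, and $m/b(m)^2\le1$ for all $m$. Proposition~\ref{prop:master} with $\eps=0$ and~\eqref{eq:Y} give
\begin{equation}\label{eq:unknown}
\sum_{(i,E)\in\mathcal E}\frac{M^2z_i}{b(M)}\le512\,(35\,\opt+2Y)=O(\log n)\cdot\opt\;.
\end{equation}

We split the sum $X$ in~\eqref{eq:X} according to the value of $M$. The pairs with $M\le n^{2/3}$ contribute at most $n^{2/3}Y$, which is $O(n^{2/3}\log n)\cdot\opt$ by~\eqref{eq:Y}.

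For a pair with $M>n^{2/3}$, we use $|E|\le16nz_i$ from Lemma~\ref{lem:basic}(v) and $b(M)\le16\sqrt M$ to obtain
\[
M|E|\le16n\,Mz_i\le\frac{256\,n}{\sqrt M}\cdot\frac{M^2z_i}{b(M)}\le256\,n^{2/3}\cdot\frac{M^2z_i}{b(M)}\;.
\]
By~\eqref{eq:unknown}, these pairs also contribute $O(n^{2/3}\log n)\cdot\opt$ in total.
\end{proof}

\end{document}
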